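\documentclass[twoside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\mc}{\mathcal}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\OO}{\mathcal O}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Xo}{\mathcal X^\circ}
\newcommand{\Yo}{\mathcal Y^\circ}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Weak approximation over surfaces]{Weak approximation over surfaces for hypersurfaces of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

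\begin{abstract}
We prove that every smooth complete intersection in $\PP^n$ with $\sum d_i^2\le n$ over the function field of a complex surface satisfies weak approximation at all places. More generally, rationally simply connected varieties over such fields satisfy the Hasse principle and weak approximation, with no condition on their reductions. The reason is that suitable spaces of sections with prescribed jets are rationally connected.
\end{abstract}

\maketitle
\tableofcontents

\section{Statement of results}\label{sec-results}

Harris and Starr \cite{HS} showed that the spaces of rational curves on a general hypersurface $X_d\subset\PP^n$ are rationally connected once $n$ is a little larger than $d^2$. The bound was lowered to $n\ge d^2$ in \cite{St}, and the theory was extended to complete intersections in \cite{dJS,DeL}. This is exactly the range in which the Tsen--Lang theorem \cite{L} gives a rational point over the function field of a surface. De Jong, He and Starr \cite{dJHS} explained the coincidence. They proved that a family of \emph{rationally simply connected} varieties over a surface has a rational section, provided that a Brauer obstruction vanishes and the fibers in codimension one are irreducible. This is the two-dimensional analogue of the theorem of Graber, Harris and Starr \cite{GHS}.

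Once a rational point exists, one wants to know how the rational points are distributed. Over the function field of a curve, a rationally connected variety has a Zariski dense set of points \cite{KMM} and satisfies weak approximation at places of good reduction \cite{HT}. Weak approximation at all places has recently been announced by Starr and Tian, see \cite{CaT,XX}. Over two-dimensional fields, weak approximation has been studied mainly for linear algebraic groups and their homogeneous spaces \cite{CGP,Z}, and it can fail for rationally connected varieties. In this paper we show that it holds throughout the Tsen--Lang range.

All fields have characteristic $0$. Let $K$ be the function field of a surface over an algebraically closed field. A \emph{place} of $K$ is the valuation $v$ of a curve on some smooth projective model of the surface, and $K_v$ is the completion. A $K$-variety $X$ satisfies \emph{weak approximation} if $X(K)$ is dense in $\prod_{v\in S}X(K_v)$ for every finite set of places $S$.

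\begin{thm}\label{thm-ci}
Let $X\subset\PP^n_K$ be a smooth complete intersection of type $(d_1,\dots,d_c)$ with $d_1^2+\dots+d_c^2\le n$. Then $X$ satisfies weak approximation, and $X(K)$ is Zariski dense.
\end{thm}

The variety need not be general, and places of bad reduction are allowed. For $n<d^2$ a smooth hypersurface may have no points at all, as the form $\sum_{0\le i,j<d}s^it^jx_{ij}^d$ over $\mathbb C(s,t)$ shows. Weak approximation is automatic for retract rational varieties, but this does not explain the theorem: by \cite{Ho}, a very general hypersurface of degree at least $5$ is not retract rational in any dimension.

Theorem~\ref{thm-ci} is a special case of a geometric statement. We call a variety, proper or not, \emph{rationally connected} if it is geometrically integral and has a rationally connected smooth projective model over the algebraic closure. Let $X\subset\PP^n$ be a smooth, connected, projective variety over an algebraically closed field. Let $U=\overline{\mc M}_{0,1}(X,1)$ be the scheme of pointed lines in $X$. Denote by $\ev:U\to X$ the evaluation and by $\pr$ the projection to the scheme of lines. We will use three hypotheses, which are essentially those of \cite{dJHS}.

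\begin{hyp}\label{hyp-lines}
The generic fiber of $\ev$ is rationally connected.
\end{hyp}

Then $\ev$ is smooth with rationally connected fibers over a dense open set $X_0\subset X$. A \emph{chain} of length $\ell$ is a sequence $(z_0,l_1,z_1,\dots,l_\ell,z_\ell)$ of \emph{vertices} $z_j\in X_0$ and lines $l_j\subset X$ with $z_{j-1},z_j\in l_j$. Chains form a smooth irreducible variety $\Ch_\ell$, and $z_0:\Ch_\ell\to X_0$ is smooth with rationally connected fibers.

\begin{hyp}\label{hyp-chains}
For some $\ell$, the generic fiber of $(z_0,z_\ell):\Ch_\ell\to X\times X$ is rationally connected.
\end{hyp}

\begin{hyp}\label{hyp-twist}
There is a \emph{very twisting} morphism $\eta:\PP^1\to U$. That is, $\ev$ is smooth along $\eta$, the curve $\ev\circ\eta$ is nonconstant and free, $\eta^*T_{\ev}$ is ample, and $\deg\eta^*T_{\pr}\ge0$.
\end{hyp}

A smooth projective variety $X\subset\PP^n$ over any field is \emph{rationally simply connected} if it satisfies these hypotheses over the algebraic closure.

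\begin{thm}\label{thm-rsc}
Let $X\subset\PP^n_K$ be rationally simply connected. If $X(K_v)\ne\emptyset$ for every place $v$, then $X(K)\neq\emptyset$ and $X$ satisfies weak approximation.
\end{thm}

Thus the hypothesis of \cite{dJHS} on the degenerate fibers is replaced by the existence of local points, which is necessary. Even for constant families the theorem has content. In a rationally connected variety, any finite set of points lies on a rational curve. Here is the statement one dimension higher.

\begin{cor}\label{cor-surf}
Let $X$ be a rationally simply connected variety of dimension at least $2$ over an algebraically closed field, for instance a smooth hypersurface with $d\ge2$ and $d^2\le n$. Then every finite collection of irreducible curves in $X$, of arbitrary genera, lies on a rational surface contained in $X$.
\end{cor}

We fiber the surface in curves and deduce these results from the following theorem. It extends the rational connectedness found in \cite{HS} to arbitrary one-parameter families with arbitrary local conditions.

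\begin{thm}\label{thm-geom}
Let $C$ be a smooth, projective, geometrically connected curve over a field $F$. Let $X\subset\PP^n_{F(C)}$ be rationally simply connected, with a point over $F(C)_v$ for every closed point $v\in C$. Suppose given nonempty open sets $W_v\subset X(F(C)_v)$ for finitely many $v$. Then $X$ has a model $\Xo\to C$, locally closed in a projective bundle, with the following properties.
\begin{enumerate}
\item Every section of $\Xo\to C$ lies in each $W_v$.
\item For every invertible sheaf $L$ on $C$ of sufficiently large degree, the $F$-scheme of sections $\sigma$ with $\sigma^*\OO(1)\cong L$ has an open subscheme which is smooth and rationally connected.
\end{enumerate}
\end{thm}

The two-stage plan of the proof, and the use of porcupines and the Abel map, come from \cite{dJHS}; twisting comes from \cite{HS}. One joins two sections by a chain of ruled surfaces. One then uses twisting to break a general section of high degree into a section of low degree and a collection of lines.

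The new difficulty is to do this inside a prescribed neighborhood at each bad fiber, and three observations overcome it. First, a small neighborhood can be realized as an affine chart in a modified projective bundle, where ruled surfaces never acquire reducible fibers. Second, two sections with the same jets of sufficiently high order can be joined inside this chart. So the maximal rationally connected quotient of the space of sections is dominated by a space of jets, which is rational. Third, generic smoothness forces $\ev$ to be smooth along a general lift of a free section, even at the bad fibers. So twisting requires no local analysis.

Section~\ref{sec-def} collects deformation theory, and section~\ref{sec-curve} proves the one-dimensional approximation theorem, which we need as a tool. Theorem~\ref{thm-geom} is proved in sections \ref{sec-fam} through \ref{sec-induct}. Section~\ref{sec-ci} checks the hypotheses for complete intersections.

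\section{Some deformation theory}\label{sec-def}

Until section~\ref{sec-proof}, $k$ is an uncountable algebraically closed field. Unless a field $F$ is mentioned, $C$ is a smooth, connected, projective curve of genus $g$ over $k$. We use the following facts freely.
\begin{enumerate}
\item[(a)] A rationally connected variety over the function field of a curve over any algebraically closed field has a Zariski dense set of rational points \cite{GHS,KMM}. A smooth projective rationally connected variety over $k((t))$ has a rational point \cite[th\'eor\`eme 7.5]{CT}.
\item[(b)] A variety which dominates a rationally connected variety with rationally connected generic fiber is rationally connected. The base of a maximal rationally connected fibration is not uniruled \cite{GHS}.
\item[(c)] Over a complete discretely valued field, smooth morphisms are open on rational points. A nonempty open set of rational points of a smooth irreducible variety is Zariski dense.
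\end{enumerate}

A set of $k$-points of an irreducible variety is \emph{thick} if it is not contained in a countable union of proper closed subsets. The preimage of a thick set under a dominant morphism is thick. If the images of countably many varieties cover a thick set, then one of these varieties is dominant.

The first two lemmas are standard; see \cite[II.1.7]{K} for the first, and \cite{KMM}, \cite[IV.6.10]{K}, \cite{HT} for the second.

\begin{lem}\label{lem-lift}
Let $\mc P\to B$ be a flat projective family of curves and let $\mc Y\to\mc P$ be smooth and quasi-projective. Let $s$ be a section over a fiber $\mc P_0$ with $H^1(\mc P_0,s^*T_{\mc Y/\mc P})=0$. Then the relative scheme of sections is smooth over $B$ at $s$. In particular, $s$ extends over an \'etale neighborhood of $0\in B$.
\end{lem}

\begin{lem}\label{lem-kmm}
Let $\mc Y\to C$ be smooth and quasi-projective, with projective, rationally connected generic fiber. Given a section $\sigma$ and an effective divisor $D$ on $C$, there is a section $\sigma'$ which agrees with $\sigma$ on $D$ and has $H^1(C,\sigma'^*T_{\mc Y/C})=0$.
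\end{lem}

\begin{defn}
A vector bundle $N$ on $C$ is \emph{$p$-positive} if $H^1(C,N\otimes A^{-1})=0$ for every invertible sheaf $A$ of degree $p$.
\end{defn}

This condition is open in families, because $\Pic^p(C)$ is proper. A $p$-positive bundle is $(p-1)$-positive, and a $1$-positive bundle is globally generated.

\begin{lem}\label{lem-interp}
Let $p\ge1$. If $H^0(C,N)$ surjects onto the direct sum of the fibers of $N$ at $g+p$ distinct points, then $N$ is $p$-positive.
\end{lem}

\begin{proof}
Otherwise Serre duality gives a nonzero map $N\to\omega_C\otimes A$ with $\deg A=p$. Its image $Q$ is an invertible quotient of $N$, so $h^0(Q)\ge g+p$. But $h^0(\omega_C\otimes A)=g+p-1$.
\end{proof}

\begin{lem}\label{lem-tooth}
Let $(B,0)$ be a smooth pointed curve. Let $\mc P$ be the blowing up of $C\times B$ at distinct points $(c_j,0)$, with exceptional curves $R_j$. Let $N$ be a vector bundle on $\mc P$ which is $p$-positive on the component $C$ of $\mc P_0$, and whose summands on $R_j$ have degree at least $\epsilon_j$. Then $N$ is $(p+\sum\epsilon_j)$-positive on the general fiber of $\mc P\to B$.
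\end{lem}

\begin{proof}
Let $\deg A=p+\sum\epsilon_j$. The bundle $N(\sum\epsilon_jR_j)\otimes A^{-1}$ is globally generated on each $R_j$ and has no $H^1$ on $C$. Hence it has no $H^1$ on $\mc P_0$. Now apply semicontinuity on the product of $B$ with the Picard variety.
\end{proof}

The next lemma converts local conditions into a model.

\begin{lem}\label{lem-model}
Let $C$ be a smooth projective curve over a field $F$, with function field $K$. Let $X\subset\PP^n_K$ be smooth, projective and geometrically connected, and let $X_0\subset X$ be dense and open. Let $S\subset C$ be a finite set outside which the closure of $X$ in $\PP^n\times C$ is smooth over $C$. For $v\in S$ let $W_v\subset X(K_v)$ be nonempty and open. Then there is a vector bundle $\mc E$ on $C$ with generic fiber $K^{n+1}$, and an open subset $\Xo$ of the closure $\mc X\subset\PP(\mc E)$ of $X$, such that:
\begin{enumerate}
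\item $\Xo$ is smooth over $C$, it equals $\mc X$ over $C\setminus S$, and its fibers over $S$ are affine spaces;
\item $\Xo(\widehat\OO_v)\subset W_v$ for $v\in S$;
\item the closure of $X\setminus X_0$ misses the fibers of $\Xo$ over $S$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $m=\dim X$, and fix $v\in S$ with uniformizer $t$. Choose a point of $W_v\cap X_0$, and affine coordinates $y_1,\dots,y_n$ on $\PP^n_{K_v}$ centered at it, so that the tangent space of $X$ is $y_{m+1}=\dots=y_n=0$. The ideal of $X$ contains polynomials $f_j\equiv y_j\bmod(y)^2$ for $j>m$. The ideal of $X\setminus X_0$ contains a polynomial $h$ with $h(0)=1$.

Put $y=t^Nu$. For large $N$, the polynomials $t^{-N}f_j$ and $h$ have integral coefficients in $u$, and they reduce to $u_j$ and $1$. Also, every point of $X(K_v)$ with integral $u$ lies in $W_v$. The closure of $X$ in $\Spec\widehat\OO_v[u]$ is flat and contains the zero section. So its closed fiber is an $m$-dimensional closed subscheme of $\{u_{m+1}=\dots=u_n=0\}$, and hence equals this affine space.

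The coordinates $(1:u_1:\dots:u_n)$ determine a lattice in $K_v^{n+1}$. Let $\mc E$ be given by these lattices at $S$ and by the standard lattice elsewhere. Obtain $\Xo$ from $\mc X$ by deleting the hyperplane at infinity in each fiber over $S$.
\end{proof}

\section{Approximation over a curve}\label{sec-curve}

We need the following theorem at places of bad reduction. We do not claim it as new. It was conjectured in \cite{HT}, and a proof by Starr and Tian is announced in \cite{CaT,XX}; see \cite{DGX,Wu} for related approximation theorems. Since we cannot refer to their manuscript, we include a proof. Lemmas \ref{lem-dilate} and \ref{lem-patch} are relative versions of the blowing up argument of J.~Xu and Z.~Xu \cite[section 3]{XX}. Degenerating a multisection to a union of sections is the idea of \cite{GHS}.

\begin{thm}\label{thm-curve}
Let $Y$ be a smooth rationally connected variety over $k(C)$. Then $Y(k(C))$ is dense in $\prod_{v\in S}Y(k(C)_v)$ for every finite set $S\subset C$.
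\end{thm}

\begin{lem}\label{lem-dilate}
Let $D$ be an effective divisor on a regular scheme $W$. Let $\mc Y\to W$ be separated and of finite type, with a section $\Phi$ along which it is smooth outside $D$. Suppose that the ideal of $D$ kills the torsion of $\Phi^*\Omega_{\mc Y/W}$, and that the quotient $\mc Q$ by the torsion is locally free. Let $\mc Y'$ be the blowing up of $\mc Y$ along $\Phi(D)$. Then $\Phi$ lifts to a section $\Phi'$ along which $\mc Y'\to W$ is smooth, and $\Phi'^*T_{\mc Y'/W}\cong\mc Q^\vee(-D)$.
\end{lem}

\begin{proof}
Work over a local ring $R$ of $W$, with $D=\{\lambda=0\}$. Near the section, write $\mc Y=\Spec R[y_1,\dots,y_n]/\mathfrak b$, with $\Phi$ given by $y=0$. Choose the coordinates so that the kernel of $\bigoplus R\,dy_j\to\mc Q$ has basis $dy_{r+1},\dots,dy_n$. Then for each $j>r$ the ideal $\mathfrak b$ contains an element congruent to $\lambda y_j$ modulo $(y)^2$.

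The lift is $y'=0$ in the chart $y=\lambda y'$. Dividing by $\lambda^2$, we find equations for this chart which are congruent to $y'_j$ modulo $(y')^2$, for $j>r$. They define a scheme $G$ which is smooth of relative dimension $r$ along the section. The ideal of $\mc Y'$ in $G$ vanishes at the generic point of the section, and the local rings of $G$ along the section are domains. So $\mc Y'=G$ near the section. The relative cotangent sheaf has basis $dy_j/\lambda$, $j\le r$, along the section, which gives the last assertion.
\end{proof}

\begin{lem}\label{lem-patch}
Let $\mc Y\to C$ be projective, and smooth with rationally connected fibers outside a finite set $S$. Let $\Yo\subset\mc Y$ be an open set containing the preimage of $C\setminus S$, and let $\sigma$ be a section of $\mc Y$. For $v\in S$ write $\widehat\OO_v=k[[t]]$. Suppose that for each $v\in S$ there is a $C$-morphism $\Phi_v$ from the punctured spectrum of $k[[t,a]]$ to $\mc Y$ which equals $\sigma$ on $\{a=0\}$ and sends the generic point of $\{t=0\}$ into $\Yo$. Then $\Yo\to C$ has a section.
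\end{lem}

\begin{proof}
Let $\Delta=\Spec k[[a]]$. Let $W\to C\times\Delta$ be a sequence of blowings up of closed points over $S\times\{0\}$, at least one over each $(v,0)$. Let $\widehat W$ be its base change to the complete local rings at the points $(v,0)$. We choose $W$ so that the $\Phi_v$ extend to a morphism $\Phi:\widehat W\to\mc Y$. Resolving also the induced rational map to a Grassmannian, we may suppose that $\mc Q=\Phi^*\Omega_{\mc Y/C}/\text{torsion}$ is locally free.

Write the closed fiber of $W$ as $W_0=C_0+E$, with $C_0\cong C$ and $E$ exceptional. Let $\widetilde S$ be the strict transform of $S\times\Delta$. There is an effective divisor $D_1$ with support $E\cup\widetilde S$ such that $\OO_E(-D_1)$ is ample. Let $D$ be a multiple of $D_1$ so large that its ideal kills the torsion of $\Phi^*\Omega_{\mc Y/C}$ and
\[
H^1\bigl(E,\mc Q^\vee(-D-C_0)|_E\bigr)=0.
\]

The morphism $\widehat W\to W$ is flat, and it is an isomorphism over $D$ and over $E$. So we can blow up $\mc Y\times_CW$ along the graph of $\Phi|_D$. Let $\mc Y'$ be the locus where the result is smooth over $W$. By lemma~\ref{lem-dilate}, the maps $\sigma$ and $\Phi|_E$ lift to a section $s_0$ of $\mc Y'$ over $W_0$, and $s_0^*T_{\mc Y'/W}$ restricts to $\mc Q^\vee(-D)$ on $E$. By lemma~\ref{lem-kmm} we may change $s_0$ on $C_0$, without changing it on the scheme $C_0\cap E$, so that $s_0^*T_{\mc Y'/W}$ has no $H^1$ on $C_0$. From the sequence
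\[
0\to\OO_E(-C_0)\to\OO_{W_0}\to\OO_{C_0}\to0
\]
it then has no $H^1$ on $W_0$. By lemma~\ref{lem-lift}, $s_0$ extends to a section $s$ over $W$.

The closed points of $\widetilde S$ lie on $E$. So along $\widetilde S$ the section $s$ stays in the chart used in lemma~\ref{lem-dilate}, and its image in $\mc Y$ agrees with $\Phi$. Therefore the generic fiber of $s$ gives a section of $\Yo$ defined over $k((a))$. The scheme of sections of $\Yo$ is locally of finite type over $k$, so it has a $k$-point.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-curve}]
We may suppose that $S$ is nonempty and $Y$ is projective. By \cite{GHS}, $Y$ has a point $\sigma$. So we may enlarge $S$ and apply lemma~\ref{lem-model} to the given open sets. This gives models $\Yo\subset\mc Y$, and we must find a section of $\Yo$.

For $v\in S$ choose $y_v\in\Yo(k[[t]])$. For a suitable $m\ge2$ there are morphisms $\gamma_v:\PP^1\to Y$, defined over $k((t^{1/m}))$, with $\gamma_v(0)=\sigma$ and $\gamma_v(\infty)=y_v$. Choose an invertible sheaf $H$ on $C$, a section $h$ of $H$ with no zero in $S$, and a section $f$ of $H^{\otimes m}$ whose zeros are simple and include $S$. In the total space of $H$ consider the curves
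\[
C_u:\quad z^m=(1-u)h^m+uf,\qquad u\in\AAA^1.
\]

The curve $C_1$ is smooth, connected, and totally ramified over $S$. Let $\tau=t^{1/m}$ be a uniformizer over $v$. The point $\gamma_v(a/\tau^N)$ extends to the punctured spectrum of $k[[\tau,a]]$, by properness. It equals $\sigma$ on $\{a=0\}$, and for large $N$ it has the same reduction as $y_v$ along $\{\tau=0\}$. So lemma~\ref{lem-patch}, applied over $C_1$, gives a $C$-morphism $C_1\to\Yo$. By lemmas \ref{lem-kmm} and \ref{lem-lift}, we can choose this morphism so that it extends to the family $C_u$ over an \'etale neighborhood of $u=1$.

Hence there is a smooth curve $A$, finite over $\AAA^1$, and a rational map $\Psi$ from the pulled back family $\mc C\to A$ to $\mc Y$, which sends the general fiber into $\Yo$. Fix a point of $A$ over $u=0$. The fiber there has a component $\{z=h\}$ isomorphic to $C$, and $\mc C\to C\times A$ is \'etale along this component wherever $h\ne0$. So $\Psi$ restricts on this component to a section $\sigma'$ of $\mc Y$. The germs of $\Psi$ at the points of this component over $S$ satisfy the hypotheses of lemma~\ref{lem-patch} for $\sigma'$. Thus $\Yo$ has a section.
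\end{proof}

\section{Families of stable sections}\label{sec-fam}

We now begin the proof of theorem~\ref{thm-geom}.

\begin{notat}\label{not-model}
Choose $X_0$ defined over $F(C)$, and so small that for each geometric point $x\in X_0$ the chains of length $\ell$ starting at $x$ dominate $X$ by their last vertex. In particular $X$ is rationally connected. Since $X$ has local points everywhere, we can enlarge the given set of places to a nonempty set $S$ as in lemma~\ref{lem-model}. Let $\Xo\subset\mc X\subset\PP(\mc E)$ be the resulting models, with projection $\pi$ to $C$. Part (1) of theorem~\ref{thm-geom} holds by construction. Spread $X_0$ out to an open set $\mc V\subset\pi^{-1}(C\setminus S)$ over which the scheme of pointed lines in the fibers of $\pi$ is smooth with rationally connected fibers.

Now extend scalars to an uncountable algebraically closed field $k\supset F$. Lines in fibers which meet $\mc V$ are free. The free lines in fibers over $C\setminus S$ form a smooth variety, which is irreducible by hypothesis~\ref{hyp-lines}. Let $\mc F$ be a smooth projective compactification of it which maps to the Grassmann bundle of lines in $\PP(\mc E)$. Let $\pr:\mc U\to\mc F$ be the universal $\PP^1$-bundle, with evaluation $\ev:\mc U\to\mc X$. A section of $\mc F\to C$ determines a $\PP^1$-subbundle of $\PP(\mc E)$ contained in $\mc X$. We call it a \emph{scroll}.
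\end{notat}

A \emph{stable section} is a stable map $h:P\to\Xo$ consisting of a section, its \emph{body}, together with trees of rational curves in fibers of $\pi$. It is \emph{free} if $h^*T_\pi$ is globally generated and has no $H^1$. Attaching a free rational curve in a smooth projective fiber preserves freeness.

Let $\mc M$ be the stack of free stable sections. It has finite type in each degree $\deg h^*\OO(1)$. It is smooth, and the nodes of a free stable section can be smoothed independently. Indeed $P\to C$ has unobstructed deformations, and lemma~\ref{lem-lift} applies. A \emph{component} means a connected component of $\mc M$.

\begin{defn}
A \emph{porcupine} is a free stable section consisting of a body $\sigma$ which meets $\mc V$, and $e\ge0$ lines, its \emph{quills}, attached at distinct points $\sigma(c_j)\in\mc V$. Its \emph{class} is
\[
\alpha(P)=\sigma^*\OO(1)\otimes\OO_C(c_1+\dots+c_e)\in\Pic(C).
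\]
\end{defn}

Porcupines have no automorphisms, and they form a dense open subscheme of $\mc M$. The Abel map $\alpha$ is a morphism on this scheme, given by the determinant of the derived pushforward of $h^*\OO(1)$ to $C$ \cite{dJHS}. Let $\mc M_L$ be the smooth scheme of porcupines of class $L$ at which $\alpha$ is smooth. Put $b=2g+1$.

\begin{lem}\label{lem-add}
Let $M$ be a component.
\begin{enumerate}
\item For each $e\ge0$ there is a unique component $M+e$ containing every curve obtained from a member of $M$ by attaching $e$ lines at distinct smooth points on its body which lie in $\mc V$. We have $(M+e)+e'=M+(e+e')$.
\item A porcupine of class $L$ with at least $b$ quills lies in $\mc M_L$.
\item Suppose $\deg L\ge\deg M+b$. The porcupines of class $L$ with body in $M$ form an irreducible variety $\Pi_L(M)$. The map from $\Pi_L(M)$ to the variety of sections in $M$ meeting $\mc V$ is smooth and surjective, with rationally connected fibers.
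\end{enumerate}
\end{lem}

\begin{proof}
The stack of members of $M$ with $e$ such lines is smooth over $M$, with irreducible or empty fibers. So it is connected, and (1) follows.

On the porcupines with a fixed body $\sigma$ and $e$ quills, $\alpha$ is the composite of a smooth map to $\operatorname{Sym}^eC$ and a translate of the usual Abel map. For $e\ge b$ the latter is a projective bundle. This gives (2) and the smoothness in (3). The fiber of $\Pi_L(M)$ over $\sigma$ maps onto a dense open subset of $|L\otimes\sigma^*\OO(-1)|$, and the fibers of this map are products of fibers of $\ev$ over $\mc V$. So it is rationally connected.
\end{proof}

Let $M_L$ be the connected component of $\mc M_L$ containing $\Pi_L(M)$. Since $\alpha$ is smooth on the stratum of porcupines with body in $M$, the variety $M_L$ is transverse to this stratum. So the general point of $M_L$ is a section.

\begin{defn}
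\emph{Equivalence} on $\mc M_L$ is the smallest equivalence relation such that the image of any morphism from a rationally connected variety to $\mc M_L$ lies in one class.
\end{defn}

Equivalent points lie in the same connected component. By lemma~\ref{lem-add}, porcupines with the same class, the same body, and at least $b$ quills are equivalent.

\begin{lem}\label{lem-pencil}
Let $P$ and $P'$ be porcupines of class $L$ lying on one scroll. Then they belong to a family of porcupines of class $L$ parametrized by an open subset of $\PP^1$. In particular, they are equivalent if both lie in $\mc M_L$.
\end{lem}

\begin{proof}
The scroll is a $\PP^1$-bundle over all of $C$, including $S$. The divisor $P-P'$ has degree $0$ on its fibers, so it is linearly equivalent to $\pi^*D$ for a divisor $D$ on $C$. Intersecting with $\OO(1)$ and pushing forward gives $\OO_C(D)=\alpha(P)\otimes\alpha(P')^{-1}=\OO_C$. So $P$ and $P'$ lie in a pencil. The members which are porcupines in $\Xo$ form an open subset of the pencil, and $\alpha$ is constant on a rational curve.
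\end{proof}

\section{Joining sections by chains of lines}\label{sec-link}

Write $K=k(C)$ and $B_v=\Xo(\widehat\OO_v)$ for $v\in S$. This is an open subset of $X_0(K_v)$. Let $J_i$ be the variety of sections of $\Xo$ over the divisor $iS$. Then $J_1$ is an affine space and $J_{i+1}\to J_i$ is a torsor under a vector bundle. So each $J_i$ is rational, and $\prod_vB_v=\varprojlim J_i(k)$.

\begin{lem}\label{lem-local}
There are an integer $i$ and a thick set $J^*\subset J_i(k)$ with the following property. Suppose $x,x'\in\prod_vB_v$ have the same image in $J_i(k)$, and this image lies in $J^*$. Then for each $v\in S$ there is a $K_v$-point of $\Ch_{2\ell}$ from $x_v$ to $x'_v$ with all its vertices in $B_v$.
\end{lem}

\begin{proof}
Fix $x\in\prod_vB_v$ and $v\in S$. The variety of lines through $x_v$ is smooth, projective and rationally connected, so it has a $K_v$-point. Thus there is a chain of length $\ell$ all of whose vertices equal $x_v$. The chains starting at $x_v$ with all vertices in $B_v$ therefore form a nonempty open set of $K_v$-points, and this set is Zariski dense among chains starting at $x_v$. By generic smoothness it contains a chain $\gamma$ at which $\Ch_\ell\to X\times X$ is smooth.

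Follow $\gamma$ and then retrace it. The result is a point of $\Ch_{2\ell}=\Ch_\ell\times_X\Ch_\ell$ lying over $(x_v,x_v)$, at which $\Ch_{2\ell}\to X\times X$ is smooth. Hence every pair close enough to $(x_v,x_v)$ is joined by a chain with vertices in $B_v$.

Let $J_i^*\subset J_i(k)$ be the set of all jets with the required property. We have shown that each $x$ maps into $J_i^*$ for some $i$. Suppose that no $J_i^*$ is thick. Choose a countable subfield $k_0\subset k$ over which the tower $(J_i)$ is defined, together with countably many proper closed subsets covering each $J_i^*$. Since $k$ has infinite transcendence degree over $k_0$, we can choose a compatible sequence of points of the $J_i(k)$, each generic over $k_0$. This sequence maps into no $J^*_i$, a contradiction.
\end{proof}

\begin{defn}
Fix $i$ as in the lemma, and put $J=J_i$ and $p_0=i\deg S+g+1$. For a component $M$, let $M^+\subset M$ be the open set of sections $\sigma$ which meet $\mc V$ and for which $\sigma^*T_\pi$ is $p_0$-positive. We call $M$ \emph{positive} if $M^+$ is nonempty.
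\end{defn}

Positive components exist. Indeed, by theorem~\ref{thm-curve} there is a section of $\Xo$ through any given points in $g+p_0$ fixed fibers over $C\setminus S$. So one irreducible family of sections dominates the product of these fibers. Generic smoothness and lemma~\ref{lem-interp} show that its general member is $p_0$-positive. By lemmas \ref{lem-lift} and \ref{lem-tooth}, attaching free rational curves to a member of $M^+$ gives a point of a positive component. In particular, $M+e$ is positive if $M$ is.

\begin{prop}\label{prop-link}
Let $M$ and $M'$ be positive components. There are a dense open subset of $M^+\times_JM'^+$ and an integer $d_0$ with the following property. If $(\sigma,\sigma')$ lies in this subset and $\deg L\ge d_0$, then the porcupines of class $L$ with body $\sigma$ are equivalent to those with body $\sigma'$.

In particular, $M+e=M'+e'$ whenever these components have the same degree and this degree is large.
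\end{prop}

\begin{proof}
The generic fiber of $\Ch_{2\ell}\to X\times X$ is rationally connected, since it dominates $X$ by the middle vertex and hypothesis~\ref{hyp-chains} applies to both halves. Let $\mc H\to\mc V\times_C\mc V$ be the space of chains of length $2\ell$ in fibers of $\pi$, with vertices in $\mc V$. It is smooth with rationally connected fibers over a dense open set $\mc W$. Choose distinct points $c_1,\dots,c_{g+1}\in C$ in the image of $\mc W$.

By the choice of $p_0$, the varieties $M^+$ and $M'^+$ are smooth over $J\times\prod_j\mc X_{c_j}$. Since $J$ is irreducible, $M^+\times_JM'^+$ is nonempty. Let $\Gamma$ be one of its irreducible components. It is smooth over $J\times\prod_j(\mc X_{c_j}\times\mc X_{c_j})$. Let $\Gamma'$ parametrize pairs $(\sigma,\sigma')\in\Gamma$ with $(\sigma(c_j),\sigma'(c_j))\in\mc W$ for all $j$, together with chains $\gamma_j\in\mc H_{c_j}$ from $\sigma(c_j)$ to $\sigma'(c_j)$. Then $\Gamma'$ is irreducible, and it dominates each of $\Gamma$, $J$ and $\prod_j\mc H_{c_j}$.

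Take a point of $\Gamma'$ lying over $J^*$. The fiber of $\Ch_{2\ell}$ over $(\sigma,\sigma')\in X(K)^2$ is a smooth rationally connected $K$-variety. We impose two kinds of open conditions on its points. At $v\in S$ the vertices should lie in $B_v$, which is possible by lemma~\ref{lem-local}. At $c_j$ the chain should reduce to $\gamma_j$, which is possible by Hensel's lemma. Theorem~\ref{thm-curve} gives a $K$-point satisfying all these conditions. Its vertices extend to sections $z_0=\sigma,z_1,\dots,z_{2\ell}=\sigma'$ of $\Xo$, and its lines extend to scrolls.

Such configurations are parametrized by countably many varieties, and their images cover a thick subset of $\Gamma'$. So one irreducible family $\Gamma''$ of configurations dominates $\Gamma'$. For each $r$, the map $\Gamma''\to\prod_j\mc X_{c_j}$ given by $z_r$ is dominant. By generic smoothness and lemma~\ref{lem-interp}, all the sections $z_r$ of a general configuration are free.

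Suppose that $\deg L\ge b+\deg z_r^*\OO(1)$ for all $r$. Adding fibers of the $r$-th scroll to $z_{r-1}$ and to $z_r$ gives two porcupines of class $L$, each with at least $b$ quills. They are equivalent by lemma~\ref{lem-pencil}. By lemma~\ref{lem-add} the choice of quills does not matter, so we can pass from each scroll to the next. There are finitely many $\Gamma$, so this proves the first assertion. The second holds because equivalent porcupines lie in the same component.
\end{proof}

\section{Twistable sections}\label{sec-twist}

\begin{defn}
A \emph{lift} of a section $\sigma$ of $\Xo$ is a section $\zeta$ of $\mc U\to C$ such that $\ev\circ\zeta=\sigma$ and $\ev$ is smooth along $\zeta$. For $p\ge1$, the lift has \emph{type $(p,s)$} if $\zeta^*T_{\ev}$ is $p$-positive and $\deg\zeta^*T_{\pr}\ge s$. A component has type $(p,s)$ if it contains a section with a lift of this type.
\end{defn}

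The section $\pr\circ\zeta$ defines a scroll containing $\sigma$, and $\zeta^*T_{\pr}$ is the normal bundle of $\sigma$ in this scroll. If $\sigma$ is free and $\zeta$ has type $(p,s)$, then $\zeta^*T_{\mc U/C}$ is globally generated and has no $H^1$. So after a deformation, $\zeta$ meets any given dense open subset of $\mc U$.

\begin{lem}\label{lem-first}
Every component $M$ has type $(1,s)$ for some integer $s$.
\end{lem}

\begin{proof}
Choose distinct $c_1,\dots,c_{g+1}\in C$ such that $\sigma(c_j)\in\mc V$ for general $\sigma\in M$. Let $\Gamma$ be the smooth irreducible variety of such sections $\sigma$ together with a line through each $\sigma(c_j)$. Apply theorem~\ref{thm-curve} to the fiber of $\ev$ over the generic point of $\sigma$. It shows that every point of $\Gamma$ comes from a section $\zeta$ of $\mc U$ with $\ev\circ\zeta=\sigma$. So an irreducible family of sections $\zeta$ dominates $\Gamma$.

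Since $\mc U$ is a smooth variety, $\mc U\to C$ is smooth along every section. By generic smoothness, for general $\zeta$ the space $H^0(\zeta^*T_{\mc U/C})$ surjects onto the tangent space of $\Gamma$. In particular it surjects onto $H^0(\sigma^*T_\pi)$. As $\sigma^*T_\pi$ is globally generated, the map $\zeta^*T_{\mc U/C}\to\sigma^*T_\pi$ is surjective at every point of $C$. Thus $\zeta$ is a lift. Passing to kernels, we see that $H^0(\zeta^*T_{\ev})$ surjects onto the sum of the fibers at the $c_j$. Now apply lemma~\ref{lem-interp}.
\end{proof}

We will improve the type by attaching very twisting curves. The next lemma identifies the resulting component.

\begin{lem}\label{lem-absorb}
Let $M$ be a positive component and let $\delta\ge1$. There are a dense open set $\mc V'\subset\mc V$ and an integer $e_1$ with the following property. For $e\ge e_1$, attaching a free rational curve of degree $\delta$ to a section in $M+e$, at a point of $\mc V'$, gives a point of $M+e+\delta$.
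\end{lem}

\begin{proof}
Let $\mc R$ be the scheme of free maps of degree $\delta$ from $\PP^1$ to fibers of $\pi$ which send $0$ into $\mc V$. Over a dense open set $\mc V'$, the evaluation $\mc R\to\mc V$ is a smooth surjection with connected fibers followed by a finite \'etale map. So if $T$ is a connected variety over $\mc V'$, every connected component of $T\times_{\mc V}\mc R$ surjects onto $T$.

Take for $T$ the irreducible variety of pairs $(P,c)$, where $P$ is a porcupine in $M+e$ with no quill over $c$, and $P(c)\in\mc V'$. Gluing defines a morphism $T\times_{\mc V}\mc R\to\mc M$. So the curve in the statement lies in the same component as a curve consisting of a body in $M^+$, a free curve of degree $\delta$, and $e$ quills. By lemma~\ref{lem-add} this component is $M'+e$, where $M'$ is positive of degree $\deg M+\delta$. There are finitely many such $M'$. By proposition~\ref{prop-link}, each of them satisfies $M'+e=M+e+\delta$ for large $e$.
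\end{proof}

\begin{prop}\label{prop-twist}
If $M$ is a positive component, then $M+e$ has type $(b,b)$ for all large $e$.
\end{prop}

\begin{proof}
By hypothesis~\ref{hyp-twist}, a general fiber of $\mc U\to C$ contains a very twisting curve. Let $\delta\ge1$ be the degree of its image in $\mc X$. This curve is free in $\mc U$, and being very twisting is an open condition. So very twisting curves of this degree cover a dense open subset of $\mc U$. Take $\mc V'$ and $e_1$ from lemma~\ref{lem-absorb}. Suppose that $e\ge e_1$ and that $M+e$ has type $(p,s)$. We claim:
\begin{enumerate}
\item $M+e+\delta$ has type $(p+1,s)$;
\item if $p\ge2$, then $M+e+1$ has type $(p-1,s+2)$.
\end{enumerate}

Let $\zeta$ be a general lift of type $(p,s)$ and let $c\in C$ be general. Attach to $\zeta$ a rational curve $R$ through $\zeta(c)$. For (1), take $R$ very twisting. For (2), take $R$ to be the fiber of $\pr$. In the second case $R$ maps isomorphically to a free line, with normal bundle $N=\OO(1)^r\oplus\OO^{r'}$. Thus
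\begin{equation}\label{eq-fiber}
T_{\pr}|_R=\OO(2),\qquad T_{\ev}|_R=\ker\bigl(H^0(N)\otimes\OO_R\to N\bigr)=\OO(-1)^{r}.
\end{equation}

The image of $\zeta\cup R$ under $\ev$ is a free stable section. It lies in $M+e+\delta$ in the first case, by lemma~\ref{lem-absorb}, and in $M+e+1$ in the second. By lemma~\ref{lem-lift} it extends to a map $\mc P\to\Xo$, with $\mc P$ as in lemma~\ref{lem-tooth}. Both $\zeta^*T_{\ev}(-c)$ and $T_{\ev}|_R$ have no $H^1$, so $T_{\ev}$ has no $H^1$ on $\zeta\cup R$. After an \'etale base change, the map therefore lifts to the smooth locus of $\ev$. Lemma~\ref{lem-tooth} and the constancy of degrees prove the claim.

By lemma~\ref{lem-first}, $M+e_1$ has some type $(1,s_0)$. So for $0\le u\le w$, the component $M+e_1+w\delta+u$ has type $(1+w-u,\,s_0+2u)$. Let $u$ run through $\delta$ consecutive nonnegative integers with $s_0+2u\ge b$, and let $w$ be large.
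\end{proof}

\section{The induction argument}\label{sec-induct}

Let $N$ be a connected component of $\mc M_L$. Let $\phi:N\dashrightarrow Z$ be the maximal rationally connected fibration of a smooth compactification of $N$, with $Z$ projective. Call $P\in N$ \emph{tame} if $\phi$ is defined at $P$ and no rational curve in $Z$ passes through $\phi(P)$. Since $Z$ is not uniruled, a very general point of $N$ is tame.

\begin{lem}\label{lem-tame}
If $P$ is tame and $P'$ is equivalent to $P$, then $P'$ is tame and $\phi(P')=\phi(P)$.
\end{lem}

\begin{proof}
We may suppose that both points lie in the image of a rationally connected variety $T$. The closure of the image of $T$ in $Z$ is rationally connected and contains $\phi(P)$, so it is a point. Hence $(P',\phi(P))$ lies in the closure of the graph of $\phi$. Let $\widetilde N$ be the normalization of this closure.

Suppose that $\phi$ is not defined at $P'$. By Zariski's main theorem, the fiber of $\widetilde N\to N$ over $P'$ lies in the exceptional locus. Since $N$ is smooth, Abhyankar's theorem \cite[VI.1.2]{K} and specialization give a contracted rational curve through every point of the exceptional locus. We obtain a rational curve in $Z$ through $\phi(P)$, a contradiction.
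\end{proof}

\begin{lem}\label{lem-break}
Let $M$ have type $(b,b)$ and let $\deg L=\deg M+b$. Some point of $\Pi_L(M)$ has an open neighborhood in the scheme of all porcupines, each of whose points $P'$ lies on a scroll together with a point of $\Pi_{\alpha(P')}(M)$.
\end{lem}

\begin{proof}
Choose a section $\sigma\in M$ meeting $\mc V$, with a lift $\zeta$ of type $(b,b)$. Let $\Sigma_0$ be the corresponding scroll. Choose a general divisor $D\in|L\otimes\sigma^*\OO(-1)|$, and let $P\in\Pi_L(M)$ be the union of $\sigma$ and the fibers of $\Sigma_0$ over $D$. It lifts to the union of $\zeta$ and $b$ fibers of $\pr$. By \eqref{eq-fiber}, the group $H^1(T_{\ev})$ on this curve equals $H^1(C,\zeta^*T_{\ev}(-D))=0$. So over an \'etale neighborhood $(B,0)$ of $P$, the universal porcupine $\mc P\to\Xo$ lifts to $\mc U$.

The composite $\mc P\to\mc U\to\mc F$ contracts the quills of $P$. By the rigidity lemma, after shrinking $B$ it factors through the contraction $\mc P\to C\times B$. We obtain a family of scrolls $\Sigma_u$, $u\in B$, with $\mc P_u\subset\Sigma_u$.

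The normal bundle of $\sigma$ in $\Sigma_0$ has degree greater than $2g-2$. By lemma~\ref{lem-lift}, after a further \'etale base change $\sigma$ extends to sections $\sigma_u$ of the $\Sigma_u$. For $u$ near $0$ these lie in $M$ and meet $\mc V$. Add to $\sigma_u$ the fibers of $\Sigma_u$ over a general member of $|\alpha(\mc P_u)\otimes\sigma_u^*\OO(-1)|$. This is the required porcupine.
\end{proof}

\begin{prop}\label{prop-rc}
Let $M$ be a positive component such that $M+e$ has type $(b,b)$ for every $e\ge0$. If $\deg L=\deg M+qb$ with $q$ sufficiently large, then $M_L$ is rationally connected.
\end{prop}

\begin{proof}
Put $\Pi_j=\Pi_L(M+jb)$ for $0\le j<q$. Let $N$ be the connected component of $\mc M_L$ containing $\Pi_{q-1}$, with fibration $\phi:N\dashrightarrow Z$. We prove by descending induction on $j$ that $\Pi_j\subset N$, and that the tame points of $\Pi_j$ have dense image in $Z$.

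By lemmas \ref{lem-break} and \ref{lem-pencil}, a general point of $N$ is equivalent to a point of $\Pi_{q-1}$. With lemma~\ref{lem-tame}, this proves the case $j=q-1$.

Suppose the statement holds for some $j\ge1$. Then $\phi$ restricts to a dominant rational map on $\Pi_j$, and a very general point of $\Pi_j$ is tame. Let $\tau$ be a general section in $M+jb$. By lemmas \ref{lem-break} and \ref{lem-pencil}, there is a family of porcupines $P_t$, of constant class and parametrized by an open set $T\subset\PP^1$, which contains $\tau$ and a porcupine $P'$ with body in $M+(j-1)b$.

Let $\sum c_r$ be a general member of $|L\otimes\alpha(\tau)^{-1}|$. Shrink $T$, keeping $\tau$ and $P'$, so that no $P_t$ has a quill over any $c_r$ and every $P_t(c_r)$ lies in $\mc V$. Let $\widetilde T$ parametrize points $t\in T$ together with a line through each $P_t(c_r)$. It has rationally connected fibers over $T$, so it is rationally connected. Attaching the lines gives a morphism $\widetilde T\to\mc M_L$.

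Therefore, for general $\tau$, a general point of $\Pi_j$ with body $\tau$ is equivalent to a point of $\Pi_{j-1}$. These points form a thick subset of $\Pi_j$, so the tame ones among them have dense image in $Z$. Lemma~\ref{lem-tame} completes the induction step.

We conclude that $N=M_L$ and that $\phi$ restricts to a dominant rational map on $\Pi_0$. Let $\Pi\subset\Pi_0$ be the open set where the body lies in $M^+$. It is smooth over $J$. Each irreducible component of $\Pi\times_J\Pi$ dominates $\Pi$, and it dominates an irreducible component of $M^+\times_JM^+$. Let $(P,P')$ be a very general point of such a component. Then $P$ is tame. By proposition~\ref{prop-link}, $P'$ is equivalent to $P$ once $\deg L$ exceeds a bound depending only on $M$. So $\phi(P)=\phi(P')$.

Hence $\phi|_\Pi$ is constant on the general fiber of $\Pi\to J$, and it factors through a dominant rational map $J\dashrightarrow Z$. But $J$ is rational and $Z$ is not uniruled. So $Z$ is a point.
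\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-geom}]
The stack $\mc M$, the open set $\mc V$ and the Abel map are defined over $F$. So $\operatorname{Gal}(\overline F/F)$ permutes the finitely many components of each degree. It preserves positivity and commutes with $M\mapsto M+e$.

Let $M$ be a positive component. By proposition~\ref{prop-link}, for large $e$ we have $M'+e=M+e$ for every conjugate $M'$ of $M$. So $M+e$ is Galois invariant. By proposition~\ref{prop-twist} it also has type $(b,b)$. Replacing $M$ by some $M+e$, we may suppose that both statements hold for all $e\ge0$.

Let $L$ be an invertible sheaf of large degree defined over $F$. Choose $0\le e<b$ with $\deg L\equiv\deg M+e\pmod b$. Then $(M+e)_L$ is rationally connected by proposition~\ref{prop-rc}. It is Galois invariant, because $\Pi_L(M+e)$ is. Its dense open subset of sections therefore descends to the required open subscheme over $F$.
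\end{proof}

\section{Lines on complete intersections}\label{sec-ci}

The following proposition is known for general complete intersections, see \cite{dJS,dJHS}, and when the scheme of lines is smooth \cite{DeL}. We give a direct proof which applies to every smooth complete intersection. The verification of the first two hypotheses is the usual one.

\begin{prop}\label{prop-ci}
Let $X\subset\PP^n_k$ be a smooth complete intersection of type $(d_1,\dots,d_c)$, with $c\ge1$, all $d_i\ge2$, and $\sum d_i^2\le n$. Then $X$ is rationally simply connected.
\end{prop}

\begin{proof}
For a form $f$ of degree $d$, write $f(x^{d-j}z^j)$ for its polarizations. Let $f_1,\dots,f_c$ be the equations of $X$.

\emph{Hypothesis~\ref{hyp-lines}.} Let $x\in X$ be general. The scheme $G=\ev^{-1}(x)\subset\PP^{n-1}$ is cut out by forms of degrees $1,\dots,d_i$, for each $i$. All lines through $x$ are free, so $G$ is smooth of the expected dimension $r=n-1-\sum d_i\ge1$. Thus $G$ is a connected complete intersection. Since $\sum d_i(d_i+1)/2\le\sum(d_i^2-1)\le n-1$, it is Fano, hence rationally connected \cite[V.2.13]{K}.

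\emph{Hypothesis~\ref{hyp-chains}.} Take $\ell=2$. Chains of two free lines, with arbitrary vertices, form a smooth variety containing $\Ch_2$ as a dense open subset. A general pair $(x,x')$ spans a line not contained in $X$. So the fiber over it is the subscheme of points $z\in\PP^n$ defined by
\[
f_i(z)=f_i(x^{d_i-j}z^j)=f_i(x'^{\,d_i-j}z^j)=0,\qquad 1\le j<d_i.
\]
There are $\sum(2d_i-1)<n$ equations, and their degrees add up to $\sum d_i^2\le n$. So the fiber is nonempty. By generic smoothness it is smooth of dimension $2(r+1)-\dim X=n-\sum(2d_i-1)$. Thus it is a connected Fano complete intersection.

\emph{Hypothesis~\ref{hyp-twist}.} First we show that $G$ contains a very free conic. Let $y,y'\in k^n$ represent general points of $G$. As $G$ is not a linear space, the line joining them is not in $G$. Substitute
\[
\mu s^2y+st\,z+\mu t^2y'
\]
into an equation of $G$ of degree $j$. The coefficient of $s^{2j-m}t^m$ is zero for $m=0$ and $m=2j$. For $0<m<2j$ it is divisible by $\mu^{|j-m|}$, and we divide by this power. In all we get $\sum_i\sum_{j\le d_i}(2j-1)=\sum d_i^2\le n$ homogeneous equations in $(\mu,z)\in k^{n+1}$. So there is a nonzero solution.

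If $\mu\ne0$, it gives a smooth conic in $G$ through $y$ and $y'$. If $\mu=0$, the equations say that the lines $\overline{yz}$ and $\overline{y'z}$ lie in $G$. These lines are free, so their union is a limit of smooth conics. In either case a general pair of points of $G$ lies on a smooth conic, and such a conic is very free. Its normal bundle is ample, so its tangent direction at $y$ moves in an open set. We may therefore choose very free conics $Q_1,\dots,Q_r$ through $y$ with independent tangent directions.

In $\PP^1\times G$, consider the union of $\PP^1\times\{y\}$ and the curves $\{t_j\}\times Q_j$, for distinct $t_j$. On each component, its normal bundle is obtained from the normal bundle of that component by allowing a simple pole at each node in the direction of the other branch \cite[lemma 2.6]{GHS}. This gives $\OO(1)^r$ on $\PP^1\times\{y\}$ and $N_{Q_j/G}\oplus\OO(1)$ on $Q_j$. So the normal bundle remains globally generated, with no $H^1$, after twisting down by one point on each of the $r+1$ components. Hence the curve deforms to the graph of a map $\theta:\PP^1\to G$ of degree $2r$, and every summand of $\theta^*T_G$ has degree at least $r+1$.

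Regard $\theta$ as a curve in $U$. We have $\theta^*T_{\ev}=\theta^*T_G$ and $\theta^*T_{\pr}=\theta^*\OO_G(-1)$. Attach $r$ fibers of $\pr$ at distinct points. The resulting curve lies in the smooth variety of pointed free lines, where $\ev$ is smooth, and $T_U$ is globally generated on each component. By lemma~\ref{lem-lift} it extends over a family as in lemma~\ref{lem-tooth}. Let $\eta$ be the general member. By that lemma and \eqref{eq-fiber}, the summands of $\eta^*T_{\ev}$ have degree at least $1$, and $\deg\eta^*T_{\pr}=-2r+2r=0$. By the same lemma $\ev\circ\eta$ is free, and it has degree $r\ge1$. So $\eta$ is very twisting.
\end{proof}

\section{Proof of the main theorems}\label{sec-proof}

\begin{proof}[Proof of theorem~\ref{thm-rsc}]
Let $k_0$ be the algebraically closed ground field. Suppose given finitely many places $v$ and nonempty open sets $W_v\subset X(K_v)$. Choose a smooth projective surface with function field $K$ on which all these places are curves. Take a general pencil of very ample divisors. Its generic member is a smooth, projective, geometrically connected curve $C$ over $F=k_0(t)$, and $F(C)=K$. None of the given curves lies in a member of the pencil, so each of them defines a closed point of $C$. Every closed point of $C$ is a place of $K$, so $X$ has points over the corresponding completion.

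By theorem~\ref{thm-geom}, the scheme of sections of $\Xo\to C$ contains a rationally connected $F$-variety. By \cite{GHS,KMM} this variety has an $F$-point. That is a point of $X(K)$ lying in every $W_v$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-ci}]
Linear equations can be eliminated without affecting the inequality, and the theorem is clear for projective space. So suppose that $c\ge1$ and all $d_i\ge2$. Our three hypotheses are insensitive to extension of the algebraically closed field. So $X$ is rationally simply connected by proposition~\ref{prop-ci}. It has a $K$-point by the Tsen--Lang theorem \cite{L}, and so theorem~\ref{thm-rsc} applies. Zariski density follows from density in $X(K_v)$ for a single place $v$.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor-surf}]
We may suppose that the collection contains at least two distinct curves $\Gamma_j$. Choose distinct plane curves $D_j$ with birational maps $D_j\dashrightarrow\Gamma_j$. Let $K$ be the function field of $\PP^2$ and let $v_j$ be the place of $D_j$. Since $X$ is smooth, the points of $X(K_{v_j})$ which reduce to the given map on $D_j$ form a nonempty open set. By theorem~\ref{thm-rsc} there is a rational map $\PP^2\dashrightarrow X$ which restricts to the given map on every $D_j$. The closure of its image is irreducible and contains every $\Gamma_j$. So it is a unirational surface, and it is rational by Castelnuovo's theorem.
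\end{proof}

\begin{rmk}
Theorem~\ref{thm-geom} gives the Hasse principle and weak approximation, with respect to the closed points of $C$, over $F(C)$ for any field $F$ over which every smooth rationally connected variety has a point. For instance, one can take $F=\mathbb C((t))$.
\end{rmk}

\end{document}
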